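# NY compacta, block decompositions, and the invariance of dimension under homeomorphisms of function spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avilés and Krupski proved that a compact space embeds in a σ-product of metrizable compacta if and only if it is M-scattered and Corson, or equivalently M-scattered and hereditarily metalindelöf. We extend this theorem to Lindelöf p-spaces. We also show that no new embedding is needed: any given embedding in a Σ-product becomes an embedding in a σ-product once its coordinates are grouped. A relative version characterizes NY-Valdivia and ω-Valdivia compacta. Finally, we prove a decomposition theorem for spaces with homeomorphic function spaces. It implies that the topology of $C_p(X)$ determines $\dim X$ for every Tychonoff space $X$. These results answer both questions posed by Avilés and Krupski.

## 1. Introduction

All spaces are Tychonoff, and $I=[0,1]$. The covering dimension $\dim$ is defined using finite cozero covers. The space $C_p(X)$ is $C(X)$ with the topology of pointwise convergence.

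We write $\Sigma(\Gamma)$ for the set of countably supported points of $I^\Gamma$. Its subspace $c_0(\Gamma)$ consists of the points having only finitely many coordinates above each $\varepsilon>0$. A *σ-product* consists of the points of a product that differ from a fixed base point in finitely many coordinates. In products of intervals or Hilbert cubes the base point is $0$.

A compact space is *Corson* if it embeds in some $\Sigma(\Gamma)$, and *Eberlein* if it embeds in some $c_0(\Gamma)$. It is *NY* if it embeds in a σ-product of metrizable compacta, and *ω-Corson* if it embeds in a σ-product of intervals. It is *NY-Valdivia* (*ω-Valdivia*) if it has an embedding in a product of Hilbert cubes (intervals) that carries a dense subset into the σ-product.

A space is *M-scattered* if every nonempty subspace has a nonempty relatively open second-countable subset. It is *σ-M-scattered* if it is a countable union of closed M-scattered subspaces. For compact spaces the two notions coincide, by the Baire category theorem [AK, Lemma 5.4].

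### Previous results

Building on [Al], [NY] and [MPZ], Avilés and Krupski proved the following.

> **[AK, Theorem 3.4].** For a compact space $K$ the following are equivalent: $K$ is NY; $K$ is Eberlein and M-scattered; $K$ is Corson and M-scattered; $K$ is hereditarily metalindelöf and M-scattered.

The later papers [AK2] and [K3] develop Alster's method for Lindelöf *scattered* spaces. In particular, [AK2, Lemma 2.4] is a precursor, for scattered spaces, of Theorem A(1) below.

Avilés and Krupski also proved that NY compactness is preserved by homeomorphisms of $C_p$-spaces. They asked two questions.

* Is every continuous image of $A(\omega_1)^\omega$ NY-Valdivia [AK, Question 4.8]? Here $A(\kappa)$ is the one-point compactification of a discrete space of size $\kappa$.
* Is the class of ω-Corson compacta preserved by homeomorphisms of $C_p$-spaces [AK, Question 5.6]? Zakrzewski [Z] proved this for linear homeomorphisms.

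The second question is related to the old problem of whether homeomorphisms of $C_p$-spaces preserve dimension; see [P2]. Pestov [P1] proved this for linear homeomorphisms, and Gul'ko [G] for uniform homeomorphisms. For arbitrary homeomorphisms, Marciszewski [M] proved that countable-dimensionality of metrizable spaces is preserved. Further invariants were found in [O] and [K1].

### New results

A *Lindelöf p-space* is a space admitting a perfect map onto a separable metrizable space. This class contains all compact spaces and all Lindelöf Čech-complete spaces.

Call $D\subseteq I^\Gamma$ *block-finite* if $\Gamma$ has a partition $\mathcal P$ into countable sets such that the support of each point of $D$ meets only finitely many members of $\mathcal P$. Under the identification $I^\Gamma=\prod_{B\in\mathcal P}I^B$, such a set lies in a σ-product of metrizable compacta.

**Theorem A.**

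1. Every countable union of Lindelöf M-scattered subspaces of $\Sigma(\Gamma)$ is block-finite.
2. For a Lindelöf p-space $X$ the following are equivalent:
   * (i) $X$ embeds in a σ-product of metrizable compacta;
   * (ii) $X$ is σ-M-scattered and embeds in some $c_0(\Gamma)$;
   * (iii) $X$ is σ-M-scattered and embeds in some $\Sigma(\Gamma)$;
   * (iv) $X$ is σ-M-scattered and hereditarily metalindelöf.

   Conditions (i)–(iii) are equivalent for every Lindelöf space.

The compact case of (2) is the theorem of Avilés and Krupski. Part (1) strengthens that theorem even for compact spaces, since it applies to every given embedding.

A *Σ-subset* of a compact space $K$ is a set $h^{-1}(\Sigma(\Gamma))$, where $h:K\to I^\Gamma$ is an embedding.

**Theorem B.** Let $K$ be compact and $D\subseteq K$.

1. Some embedding of $K$ in a product of Hilbert cubes carries $D$ into the σ-product if and only if $D$ is covered by countably many M-scattered compacta lying in a single Σ-subset of $K$.
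2. Some embedding of $K$ in a product of intervals carries $D$ into the σ-product if and only if $D$ is covered by countably many finite-dimensional M-scattered compacta lying in a single Σ-subset of $K$.
3. For every $\kappa$, every continuous image of $A(\kappa)^\omega$ is ω-Valdivia.

Taking $D$ dense in (1) and (2) characterizes NY-Valdivia and ω-Valdivia compacta. Part (3) answers the first question, with a stronger conclusion than was asked for.

**Theorem C.** Suppose that $C_p(X)$ and $C_p(Y)$ are homeomorphic.

1. Every nonempty Baire subspace of $Y$ has a nonempty relatively open subset that embeds in $X$.
2. If $Y$ is hereditarily Lindelöf, then $Y$ is a countable union of closed sets, each homeomorphic to a closed subset of $X$.
3. $\dim X=\dim Y$.
4. If $X$ and $Y$ are compact and $X$ is ω-Corson, then $Y$ is ω-Corson.

Part (4) answers the second question. By (3), the spaces $C_p(2^\omega)$, $C_p(I)$, $C_p(I^2),\dots$ are pairwise non-homeomorphic.

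Statement (3) was announced in the 2014 preprint [K2]. To my knowledge that preprint was withdrawn, and recent accounts such as [LV] record only the linear and uniform cases. Nothing from [K2] is used here.

### Tools from dimension theory

We use the following classical facts; see [E1] and [E2].

* **Mardešić's factorization theorem.** A continuous map from a compact space of dimension at most $d$ to a metrizable space factors through a continuous surjection onto a metrizable compactum of dimension at most $d$.
* $\dim X=\dim\beta X$.
* The limit of an inverse sequence of metrizable compacta of dimension at most $d$ has dimension at most $d$.
* Separable metrizable spaces satisfy the subspace theorem and the countable closed sum theorem. The finite-dimensional ones embed in finite-dimensional cubes.

## 2. Proof of Theorem A(1)

Subsets of block-finite sets are block-finite. So are countable unions: the equivalence relation generated by countably many partitions into countable sets has countable classes.

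**Lemma 1.** Let $D\subseteq I^\Gamma$ and let $C\subseteq\Gamma$ be countable. If $D_\gamma=\{x\in D:x(\gamma)>0\}$ is block-finite for every $\gamma\notin C$, then $D$ is block-finite.

*Proof.* For $\gamma\notin C$, fix a partition $\mathcal P_\gamma$ witnessing that $D_\gamma$ is block-finite. Let $[\xi]_\gamma$ be its member containing $\xi$. We prove by induction on $|A|$ that every $A\subseteq\Gamma\setminus C$ has a partition into countable sets such that the support of each $x\in D$ meets finitely many of them. Taking $A=\Gamma\setminus C$ and adding the block $C$ then proves the lemma.

The countable case is trivial. Let $|A|=\kappa>\omega$, and enumerate $A$ in type $\kappa$. For $\alpha<\kappa$, let $A_\alpha$ be the smallest subset of $A$ that contains the first $\alpha$ elements and satisfies
$$\gamma,\xi\in A_\alpha\ \Longrightarrow\ A\cap[\xi]_\gamma\subseteq A_\alpha .$$
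These sets form a continuous increasing chain with union $A$. Moreover, $A_0=\emptyset$ and $|A_\alpha|\le|\alpha|+\omega<\kappa$. Thus the layers $L_\alpha=A_{\alpha+1}\setminus A_\alpha$ partition $A$.

Suppose that the support of $x\in D$ meets $A$. Let $L_\alpha$ be the first layer it meets, and choose $\gamma\in L_\alpha$ with $x(\gamma)>0$. If $B\in\mathcal P_\gamma$ meets $L_\beta$, where $\beta\ge\alpha$, then $B\cap A\subseteq A_{\beta+1}$. Hence $B$ meets at most one layer of index at least $\alpha$. Since $x\in D_\gamma$, its support meets finitely many members of $\mathcal P_\gamma$, and therefore finitely many layers.

Now partition each layer using the inductive hypothesis. ∎

To prove Theorem A(1), it suffices to treat one Lindelöf M-scattered subspace $X\subseteq\Sigma(\Gamma)$. Let $O$ be the union of all block-finite open subsets of $X$. Every Lindelöf subspace of $O$ is block-finite, so it is enough to show that $O=X$.

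Suppose that $F=X\setminus O$ is nonempty. There are $x\in F$ and a closed neighbourhood $N$ of $x$ in $X$ such that $N\cap F$ is second-countable. Let $C$ be the union of the supports of the points of a countable dense subset of $N\cap F$. Then $C$ is countable and contains the support of every point of $N\cap F$.

For $\gamma\notin C$, the set $\{z\in N:z(\gamma)>0\}$ is therefore contained in $O$. It is $F_\sigma$ in $X$, hence Lindelöf, hence block-finite. By Lemma 1, $N$ is block-finite. This gives $x\in O$, a contradiction. ∎

## 3. Proof of Theorem A(2)

The next lemma is a form of the shrinking theorem of Gruenhage and Michael [GM].

**Lemma 2.** Let $X$ be Lindelöf and hereditarily metalindelöf. Every family $\mathcal O$ of open sets has a point-countable refinement by cozero sets of $X$ with the same union.

*Proof.* Choose a point-countable open cover $\mathcal U=\{U_\alpha:\alpha<\kappa\}$ of $\bigcup\mathcal O$ such that each closure $\overline{U_\alpha}$, taken in $X$, lies in a member of $\mathcal O$. These closures are Lindelöf. Closing off in countably many steps, we find a countable $\mathcal C_\alpha\subseteq\mathcal U$ containing $U_\alpha$ such that
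$$W_\alpha:=\bigcup\mathcal C_\alpha=\bigcup\{\overline U:U\in\mathcal C_\alpha\}.$$
The set $W_\alpha$ is Lindelöf. Cover it by a countable family $\mathcal V_\alpha$ of cozero sets, where each $V\in\mathcal V_\alpha$ lies in a chosen $U(\alpha,V)\in\mathcal C_\alpha$.

Keep the pair $(\alpha,V)$ if $U(\alpha,V)\notin\bigcup_{\beta<\alpha}\mathcal C_\beta$. Each member of $\mathcal U$ is chosen for only countably many kept pairs, so the kept sets form a point-countable family. If $\alpha$ is least with $x\in W_\alpha$, then every $V\in\mathcal V_\alpha$ containing $x$ is kept. So the kept sets cover $\bigcup\mathcal O$. ∎

Assume now that $X$ is Lindelöf. The implication (ii)⇒(iii) is trivial, and (iii)⇒(i) follows from Theorem A(1).

**(i) implies (ii) and (iv).** Regard $X$ as a subspace of the σ-product, and take supports with respect to its base point. For a finite set $B$ of indices, put
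$$U_B=\{x\in X:B\subseteq\operatorname{supp}x\},\qquad X_B=\{x\in X:\operatorname{supp}x=B\}.$$
Then $U_B$ is open and $X_B$ is second-countable.

The closed set $X_n=\{x\in X:|\operatorname{supp}x|\le n\}$ is M-scattered. Indeed, if $\emptyset\ne A\subseteq X_n$ and $B$ is a support of largest size among the points of $A$, then $\emptyset\ne A\cap U_B\subseteq X_B$. Thus $X$ is σ-M-scattered.

Each factor embeds in $\prod_k[0,2^{-k}]$ with its base point sent to $0$. This gives (ii).

Let $\mathcal V$ be an open cover of a subspace $A\subseteq X$. For each finite $B$, choose a countable $\mathcal V_B\subseteq\mathcal V$ covering $A\cap X_B$. Each point lies in finitely many sets $U_B$. So the sets $V\cap U_B$, for $V\in\mathcal V_B$, form a point-countable open refinement of $\mathcal V$. This gives (iv).

**(iv) implies (iii) for Lindelöf p-spaces.** The argument adapts [AK, Proposition 3.7]. Call $S\subseteq X$ *good* if its points are separated by a family of continuous functions $X\to I$, only countably many of which are nonzero at any given point of $X$. Subsets of good sets are good. We need two observations.

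(a) *If $\mathcal O$ is a family of open sets and $S\cap O$ is good for all $O\in\mathcal O$, then $S\cap\bigcup\mathcal O$ is good.*

Take functions $w:X\to I$ whose cozero sets form a refinement as in Lemma 2. Let $\mathcal F_w$ witness that $S\cap\{w>0\}$ is good. The functions $w$ and $wf$, for $f\in\mathcal F_w$, form the required family.

(b) *If $O$ is open, $S\cap O$ is good and $S\setminus O$ is second-countable, then $S$ is good.*

Start with a family witnessing that $S\cap O$ is good. By Lemma 2, we may add a point-countable family of functions whose cozero sets have union $O$. Then add countably many functions separating the points of $S\setminus O$.

Now let $S$ be M-scattered. By (a), there is a largest open set $O$ for which $S\cap O$ is good. If $S\not\subseteq O$, some open $U$ meets $S\setminus O$ in a nonempty second-countable set. By (b), $S\cap U$ is good, so $U\subseteq O$, a contradiction. Thus every M-scattered subspace is good.

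Finite unions of closed M-scattered sets are M-scattered. Hence $X$ is the union of an increasing sequence of good sets, and so is good. We obtain a continuous injection $X\to\Sigma(\Gamma)$. Its diagonal product with a perfect map onto a subspace of $I^\omega$ is perfect and injective. It therefore embeds $X$ in $\Sigma(\Gamma\sqcup\omega)$. ∎

**Remark.** The Lindelöf hypothesis cannot be dropped from (1). The characteristic functions of the sets $([0,\alpha)\times\{0\})\cup\{(\alpha,1)\}$, for $\alpha<\omega_1$, form a discrete subspace of $\Sigma(\omega_1\times2)$ that is not block-finite.

The p-space hypothesis cannot be dropped from (iv)⇒(iii). The one-point Lindelöfication of an uncountable discrete space satisfies (iv) and has uncountable tightness, whereas $\Sigma(\Gamma)$ has countable tightness.

## 4. Proof of Theorem B

**Lemma 3.** Let $K_1,K_2,\dots$ be finite-dimensional closed subsets of a compact space $K$, and let $v:K\to\mathbb R^{\mathbb N}$ be continuous. There is a countable $\mathcal G\subseteq C(K)$ such that:

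* (a) all members of $\mathcal G$ vanish on $v^{-1}(0)$;
* (b) at each point of $\bigcup_jK_j$, only finitely many members of $\mathcal G$ are nonzero;
* (c) if $g(x)=g(y)$ for all $g\in\mathcal G$, then $v(x)=v(y)$.

*Proof.* Superscripts denote coordinates. Put $v_1=v$, and suppose that $v_j:K\to\mathbb R^{\mathbb N}$ has been defined. Factor $v_j|K_j$ through a finite-dimensional metrizable compactum, embed that compactum in a cube, and apply Tietze's theorem to both factors. This gives continuous maps $p_j:K\to I^{d_j}$ and $q_j:I^{d_j}\to\mathbb R^{\mathbb N}$, with $d_j$ finite, such that $v_j=q_j\circ p_j$ on $K_j$. Put
$$u_j=\sum_k2^{-k}\min(1,|v_j^k|),\qquad v_{j+1}=u_j\cdot(v_j-q_j\circ p_j).$$
Let $\mathcal G_j$ consist of $u_j$, the coordinates of $u_jp_j$, and $v_j^j$. Set $\mathcal G=\bigcup_j\mathcal G_j$.

The finite family $\mathcal G_j$ vanishes on $v_j^{-1}(0)$, and $v_{j+1}^{-1}(0)\supseteq v_j^{-1}(0)\cup K_j$. This proves (a) and (b).

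Suppose that all members of $\mathcal G$ agree at $x$ and $y$, and fix $k$. We show that $v_j^k(x)=v_j^k(y)$ by downward induction on $j\le k$. For $j=k$ this holds because $v_k^k\in\mathcal G$. Let $j<k$. If $u_j(x)=u_j(y)=0$, then $v_j(x)=v_j(y)=0$. Otherwise $p_j(x)=p_j(y)$, and at both points
$$v_j^k=v_{j+1}^k/u_j+q_j^k\circ p_j .$$
This completes the induction. The case $j=1$ gives (c). ∎

**Necessity in (1) and (2).** Given the embedding, let $K_n$ be the set of points whose image has support of size at most $n$. These compact sets cover $D$ and lie in one Σ-subset. They are M-scattered, as shown in Section 3. In case (2) they are also finite-dimensional, because $\{x\in I^\Gamma:|\operatorname{supp}x|\le n\}$ has dimension at most $n$. This last fact is due to Engelking and Pol; see the proof of [MPZ, Proposition 3.3].

**Sufficiency in (1) and (2).** We may assume that $K\subseteq I^\Gamma$ and $D\subseteq\bigcup_jK_j\subseteq K\cap\Sigma(\Gamma)$, where the $K_j$ are the given compacta. By Theorem A(1), some partition $\mathcal P$ witnesses that $\bigcup_jK_j$ is block-finite. Grouping the coordinates, and padding finite blocks with zeros, proves (1).

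For (2), apply Lemma 3 to each projection $K\to I^B$, for $B\in\mathcal P$. The union of the resulting families separates the points of $K$. Only finitely many of its members are nonzero at any point of $\bigcup_jK_j$. Their positive and negative parts, rescaled to take values in $I$, give the required embedding.

**Proof of (3).** Let $f:A(\kappa)^\omega\to K$ be a continuous surjection. The domain is Corson, and continuous images of Corson compacta are Corson [MR]. So $K$ is a Σ-subset of itself.

Let $Z_n$ consist of the sequences equal to the point at infinity from coordinate $n$ on. These sets are compact and scattered, and their union is dense. Each $f(Z_n)$ is therefore compact and scattered, hence M-scattered and zero-dimensional. Apply (2) to the dense set $D=\bigcup_nf(Z_n)$. ∎

## 5. Continuous supports for nonlinear maps

A σ-ideal $\mathcal I$ of subsets of a space $Y$ is *local* if $S\in\mathcal I$ whenever every point of $S$ has a neighbourhood $U$ with $U\cap S\in\mathcal I$. We use two examples.

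* On a hereditarily Lindelöf space, every σ-ideal is local.
* For $B\subseteq Y$, the sets whose intersection with $B$ is meagre in $B$ form a local σ-ideal. This is the Banach category theorem.

We write $\pi$ for the projection of a product onto its last factor $Y$. Recall that a projection along a compact factor is a closed map.

**Lemma 4.** Let $\mathcal I$ be a local σ-ideal on $Y$, let $Z$ be compact, and let $R\subseteq Z\times Y$ be closed. Suppose that $S\subseteq\pi(R)$ and $S\notin\mathcal I$. Then there is $(z,y)\in R$ with $y\in S$ such that $\pi(R\cap N)\notin\mathcal I$ for every neighbourhood $N$ of $(z,y)$.

*Proof.* Suppose not, and let $y\in S$. Cover the compact fibre of $R$ over $y$ by finitely many open sets $N_j$ with $\pi(R\cap N_j)\in\mathcal I$. Then $U=Y\setminus\pi(R\setminus\bigcup_jN_j)$ is a neighbourhood of $y$, and $U\cap S\subseteq\bigcup_j\pi(R\cap N_j)$. Locality gives $S\in\mathcal I$, a contradiction. ∎

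Let $bX$ be a compactification of $X$. A statement about functions on $X$ holds *near* $A\subseteq bX$ if it holds on $U\cap X$ for some neighbourhood $U$ of $A$ in $bX$.

Call a unital subring $E\subseteq C(X)$ *rich* if there is a compactification $bX$ with the following property: for all disjoint finite $A,B\subseteq bX$, some $u\in E$ equals $0$ near $A$ and $1$ near $B$. For example, $C(X)$ is rich, with $bX=\beta X$. We always give $E$ the topology of pointwise convergence on $X$.

**Proposition 5.** Let $E\subseteq C(X)$ be rich, and let $\varphi:E\to C_p(Y)$ be continuous with $\varphi(0)=0$. Let $\mathcal I$ be a local σ-ideal on $Y$ with $Y\notin\mathcal I$, and let $\varepsilon>0$. Then there are a closed set $P\notin\mathcal I$, numbers $\delta>0$ and $n\ge0$, and continuous maps $a_1,\dots,a_n:P\to X$ such that, for all $y\in P$ and $g\in E$,
$$|g(a_i(y))|<\delta\ \text{ for all }i\le n\quad\Longrightarrow\quad|\varphi(g)(y)|\le\varepsilon .$$

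The closed relations used below, and their stratification by length, come from the finite-support method of Okunev and Marciszewski ([M], [O]; see also [K1]). That method gives finite-valued supports. The new step is to apply it a second time, at the functions witnessing that the length is minimal. This makes the supports single-valued on a *closed* set.

*Proof.* Fix $bX$ witnessing richness. For $u\in C(X)$ and $z\in bX$, put
$$|u|_z=\inf_{U}\ \sup_{x\in U\cap X}|u(x)|\in[0,\infty],$$
where $U$ ranges over the neighbourhoods of $z$. The sets $\{z:|u|_z<\eta\}$ are open, and $|u|_z=|u(z)|$ for $z\in X$.

For $f\in E$, $\eta,\theta>0$ and $m\ge0$, let $R_m(f,\eta,\theta)$ be the set of all $(b,y)\in(bX)^m\times Y$ such that, for every $g\in E$,
$$|g-f|_{b_k}<\eta\ \text{ for all }k\le m\quad\Longrightarrow\quad|\varphi(g)(y)-\varphi(f)(y)|\le\theta .$$
For fixed $g$, the failure of this implication is an open condition on $(b,y)$. Thus $R_m(f,\eta,\theta)$ is closed, and so is its projection $Y_m(f,\eta,\theta)\subseteq Y$. Continuity of $\varphi$ at $f$ gives:

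$(*)$ For all $f$, $\theta$ and $y$, there are $m$, a rational $\eta>0$ and $b\in X^m$ with $(b,y)\in R_m(f,\eta,\theta)$.

**Step 1: minimal length and witnesses.** By $(*)$, there is $\delta>0$ such that $Y_n(0,\delta,\varepsilon)\notin\mathcal I$ for some $n$. Fix this $\delta$ and take the least such $n$. If $n=0$, take $P=Y_0(0,\delta,\varepsilon)$.

Otherwise apply Lemma 4 to
$$R=R_n(0,\delta,\varepsilon),\qquad S=Y_n(0,\delta,\varepsilon)\setminus Y_{n-1}(0,\delta,\varepsilon),$$
obtaining a point $(p,y_0)$. For each $i\le n$, deleting $p_i$ gives a pair outside $R_{n-1}(0,\delta,\varepsilon)$. So there is $f_i\in E$ with $|f_i|_{p_j}<\delta$ for all $j\ne i$ and $|\varphi(f_i)(y_0)|>\varepsilon$.

Choose $\theta>0$ and a closed neighbourhood $N$ of $(p,y_0)$ such that, for all $(a,y)\in N$ and $i\le n$,
$$|f_i|_{a_j}<\delta\quad(j\ne i),\qquad|\varphi(f_i)(y)|>\varepsilon+\theta.\tag{1}$$
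The set $G_0=R\cap N$ is closed, and $\pi(G_0)\notin\mathcal I$.

**Step 2: trapping a coordinate.** We claim that, for all $i\le n$, $m\ge0$ and $\eta>0$,
$$(a,y)\in G_0\ \text{ and }\ (b,y)\in R_m(f_i,\eta,\theta)\quad\Longrightarrow\quad a_i\in\{b_1,\dots,b_m\}.\tag{2}$$

Suppose otherwise. Choose $u\in E$ equal to $0$ near $a_i$ and equal to $1$ near
$$\{b_1,\dots,b_m\}\cup\{a_j:a_j\ne a_i\}.$$
Put $g=uf_i$. By (1), $|g|_{a_j}<\delta$ for every $j\le n$, so $|\varphi(g)(y)|\le\varepsilon$. Also $g=f_i$ near every $b_k$, so $|\varphi(g)(y)-\varphi(f_i)(y)|\le\theta$. Together these inequalities contradict (1). This proves (2).

By $(*)$, for each $y$ and $i$ some tuple $b$ as in (2) has all its coordinates in $X$. Hence $G_0\subseteq X^n\times Y$.

**Step 3: making the coordinates unique.** We construct closed sets $G_0\supseteq G_1\supseteq\dots\supseteq G_n$ such that $\pi(G_i)\notin\mathcal I$ and, for $i\geq 1$,
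$$(a,y),(a',y)\in G_i\quad\Longrightarrow\quad a_i=a_i'.\tag{3}$$

Suppose that $G_{i-1}$ is given. By $(*)$, there are $\eta$ and $m$ with
$$\pi(G_{i-1})\cap Y_m(f_i,\eta,\theta)\notin\mathcal I .$$
Fix this $\eta$ and take the least such $m$. By (2), $m\ge1$. The set
$$H=\{(a,b,y):(a,y)\in G_{i-1},\ (b,y)\in R_m(f_i,\eta,\theta)\}$$
is closed in $(bX)^{n+m}\times Y$. By minimality of $m$, the set $S'=\pi(H)\setminus Y_{m-1}(f_i,\eta,\theta)$ is not in $\mathcal I$. Apply Lemma 4 to $H$ and $S'$, obtaining $(r,q,y_1)\in H$.

The coordinates of $q$ are distinct, since deleting a repeated coordinate would put $y_1$ in $Y_{m-1}(f_i,\eta,\theta)$. By (2), $r_i=q_l$ for some $l$. Choose disjoint closed neighbourhoods $W$ of $q_l$ and $W'$ of $\{q_k:k\ne l\}$ in $bX$. Put
$$H'=\{(a,b,y)\in H:a_i\in W,\ b_k\in W'\text{ for all }k\ne l\}.$$
This is a closed neighbourhood of $(r,q,y_1)$ in $H$, so $\pi(H')\notin\mathcal I$. Let $G_i$ be the image of $H'$ under $(a,b,y)\mapsto(a,y)$. It is a closed subset of $G_{i-1}$, and $\pi(G_i)=\pi(H')$.

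Let $(a,y),(a',y)\in G_i$, and choose $b$ with $(a,b,y)\in H'$. By (2), both $a_i$ and $a_i'$ are coordinates of this same tuple $b$. Both lie in $W$, while $b_k\notin W$ for $k\ne l$. Hence $a_i=b_l=a_i'$, which proves (3).

Finally, $G_n$ is the graph of a map from the closed set $P=\pi(G_n)$ into the compact space $(bX)^n$. The graph is closed, so the map is continuous. Its values lie in $X^n$ by Step 2. The inclusion $G_n\subseteq R$ gives the required implication. ∎

**Proposition 6.** Let $E\subseteq C(X)$ and $F\subseteq C(Y)$ be rich subrings that are homeomorphic. Let $\mathcal I$ be a local σ-ideal on $Y$ with $Y\notin\mathcal I$. Then some closed subset of $Y$ that is not in $\mathcal I$ is homeomorphic to a closed subset of $X$.

*Proof.* After a translation, we have a homeomorphism $\varphi:E\to F$ with $\varphi(0)=0$. Proposition 5 with $\varepsilon=1/2$ gives a closed set $P_0\notin\mathcal I$, a number $\delta$, and maps $a_1,\dots,a_n:P_0\to X$.

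We define closed sets $P_0\supseteq P_1\supseteq\dots\supseteq P_n$, none of them in $\mathcal I$. Given $P_{i-1}$, put
$$\mathcal J_i=\{T\subseteq X:P_{i-1}\cap a_i^{-1}(T)\in\mathcal I\}.$$
This is a σ-ideal with $X\notin\mathcal J_i$. It is local because $\mathcal I$ is local and $a_i$ is continuous.

Apply Proposition 5 to $\varphi^{-1}$, the ideal $\mathcal J_i$ and the number $\delta/2$. We obtain a closed set $Q_i\notin\mathcal J_i$ and finitely many continuous maps $b_{ij}:Q_i\to Y$ such that, for $x\in Q_i$ and $h\in F$,
$$h(b_{ij}(x))=0\ \text{ for all }j\quad\Longrightarrow\quad|\varphi^{-1}(h)(x)|\le\delta/2.\tag{4}$$
Put $P_i=P_{i-1}\cap a_i^{-1}(Q_i)$.

Every $y\in P_n$ equals one of the points $b_{ij}(a_i(y))$. Otherwise, richness gives $h\in F$ that vanishes at all these points and has $h(y)=1$. By (4), the function $g=\varphi^{-1}(h)$ satisfies $|g(a_i(y))|<\delta$ for every $i$. Hence $|h(y)|\le1/2$, a contradiction.

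Consequently, for some $i$ and $j$, the closed set
$$P=\{y\in P_n:b_{ij}(a_i(y))=y\}$$
is not in $\mathcal I$. The map $a_i|P$ is an embedding, with inverse $b_{ij}$. Its image is the closed set
$$\{x\in Q_i:b_{ij}(x)\in P\text{ and }a_i(b_{ij}(x))=x\}.\qquad∎$$

## 6. Proof of Theorem C

We may assume that $X$ and $Y$ are nonempty. Fix a homeomorphism $\varphi:C_p(X)\to C_p(Y)$.

**(1)** Let $B\subseteq Y$ be a nonempty Baire subspace. Apply Proposition 6 to the ideal of sets whose intersection with $B$ is meagre in $B$. We obtain a closed set $P$ that embeds in $X$ and has nonmeagre intersection with $B$. Since $P\cap B$ is closed in $B$, it has nonempty interior in $B$.

**(2)** Let $\mathcal I$ be the σ-ideal generated by the closed subsets of $Y$ that are homeomorphic to closed subsets of $X$. It is local because $Y$ is hereditarily Lindelöf. By Proposition 6, $Y\in\mathcal I$.

This argument needs only a homeomorphism between rich subrings of $C(X)$ and $C(Y)$. We use it in that form next.

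**(3)** We reduce to separable metrizable spaces, following the strategy of Pestov and Gul'ko. By symmetry, it suffices to assume $\dim X\le d<\infty$ and prove $\dim Y\le d$.

For a countable $E\subseteq C(X)$, let $X_E$ be the image of the evaluation map $X\to\mathbb R^E$. Let $bX_E$ be its closure in the metrizable compactum $[-\infty,\infty]^E$. Identify each member of $E$ with the corresponding coordinate function on $X_E$. This identification preserves algebraic operations and the pointwise topology. We use the same notation for $Y$.

For rationals $r<s$, fix a continuous $\lambda_{r,s}:\mathbb R\to I$ equal to $0$ on $(-\infty,r]$ and to $1$ on $[s,\infty)$. Call a unital subring *saturated* if it is closed under all the operations $f\mapsto\lambda_{r,s}\circ f$. A countable set generates a countable saturated ring.

*Claim 1. A countable saturated ring $E$ is rich as a subring of $C(X_E)$.*

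Distinct points $a,b\in bX_E$ differ at some coordinate $f\in E$. So for suitable $r<s$, one of $\lambda_{r,s}\circ f$ and $1-\lambda_{r,s}\circ f$ equals $0$ near $a$ and $1$ near $b$. Call it $u_{ab}$. For disjoint finite $A,B\subseteq bX_E$, the function
$$\prod_{a\in A}\Bigl(1-\prod_{b\in B}(1-u_{ab})\Bigr)$$
belongs to $E$, and equals $0$ near $A$ and $1$ near $B$.

*Claim 2. Every countable $E\subseteq C(X)$ is contained in a countable $E'\subseteq C(X)$ with $\dim bX_{E'}\le d$.*

Extend the evaluation map to $\beta X\to bX_E$. By Mardešić's theorem, it factors through a surjection $p:\beta X\to Z$, where $Z$ is a metrizable compactum with $\dim Z\le d$. Add to $E$ the functions $(t\circ p)|X$, where $t$ runs through a countable point-separating subset of $C(Z)$. For the resulting set $E'$, the space $bX_{E'}$ is homeomorphic to $Z$.

Now take a finite cozero cover of $Y$, consisting of the sets $\{v_j\ne0\}$ for $j\le k$. Put $E_0=\{\varphi^{-1}(v_j):j\le k\}$. Given $E_m$, use Claim 2 to choose a countable $E_{m+1}$ with $\dim bX_{E_{m+1}}\le d$ that contains

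* the saturated ring generated by $E_m$, and
* the preimage under $\varphi$ of the saturated ring generated by $\varphi(E_m)$.

Then $E=\bigcup_mE_m$ and $F=\varphi(E)$ are countable saturated rings. The compactum $bX_E$ is the inverse limit of the compacta $bX_{E_m}$, $m\ge1$. Hence $\dim bX_E\le d$.

By Claim 1, $E$ and $F$ are rich subrings of $C(X_E)$ and $C(Y_F)$, and $\varphi$ restricts to a homeomorphism between them. By the proof of (2), the separable metrizable space $Y_F$ is a countable union of closed sets that embed in $X_E$. The subspace and countable sum theorems give $\dim Y_F\le d$.

Since $v_j\in F$, the sets $\{v_j\ne0\}$ also define an open cover of $Y_F$. This cover has a finite open refinement in which every point lies in at most $d+1$ sets. Open subsets of $Y_F$ are cozero. Pulling back to $Y$ gives a finite cozero refinement of the original cover with the same bound. Therefore $\dim Y\le d$.

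**(4)** We use two published results. First, the class of Eberlein compacta is preserved by homeomorphisms of $C_p$-spaces of compact spaces [Ar, Corollary IV.1.8]. Second, a compact space is ω-Corson if and only if it is Eberlein and every nonempty subspace has a nonempty relatively open subset that is second-countable and finite-dimensional [AK, Theorem 3.8].

By the first result, $Y$ is Eberlein. Let $\emptyset\ne A\subseteq Y$. By (1), the compact set $\overline A$ has a nonempty relatively open subset $V$ that embeds in $X$. The set $V\cap A$ is nonempty and open in $A$, and it embeds in the ω-Corson space $X$. It therefore has a nonempty relatively open subset that is second-countable and finite-dimensional. By the second result, $Y$ is ω-Corson. ∎
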